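\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem*{rigidity}{Rigidity Theorem}

\let\leq\leqslant
\let\geq\geqslant
\newcommand{\setA}{\mathbb{A}}
\newcommand{\setC}{\mathbb{C}}
\newcommand{\setQ}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}

\title{Every non-equilateral triangle is two-Ramsey in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every $2$-coloring of the plane contains a monochromatic congruent copy of every non-equilateral triangle.
This confirms a conjecture of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus (1975).
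No regularity of the coloring is assumed.
The proof combines a new argument for measurable colorings with a recent rigidity theorem for the algebraic plane, which we extend to arbitrary real distances.
\end{abstract}

\section{Introduction}

A \emph{triangle} is a set of three distinct points in the plane, possibly collinear.
A \emph{copy} of a set $T$ is its image under a rotation followed by a translation.
We say that a coloring of the plane \emph{avoids} $T$ if no copy of $T$ is monochromatic.

If copies may also be rescaled, then nothing can be avoided: by Gallai's theorem~\cite{Rado45}, every finite coloring of the plane contains a monochromatic homothetic image of every finite set.
This freedom of scale is what Davies, Keller, Kleist, Smorodinsky, and Walczak~\cite{DKKSW} used to solve Ringel's problem on coloring tangent circles of arbitrary radii.
Once the scale is fixed, already the smallest configurations lead to hard questions.

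\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item \emph{The pair problem.} How many colors are needed to avoid a pair of points?
\item \emph{The equilateral problem.} Can two colors avoid equilateral triangles of two different sizes simultaneously?
\item \emph{The triangle problem.} Which triangles can be avoided with two colors?
\end{enumerate}

The \emph{pair problem} is the Hadwiger--Nelson problem, or Ringel's problem for congruent circles.
Seven colors suffice.
De Grey~\cite{deGrey18} showed that four do not, and a recent preprint of OpenAI~\cite{OpenAI26} shows that five do not either.

The other two problems come from the papers in which Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus founded Euclidean Ramsey theory~\cite{EGMRSS1,EGMRSS3}.
Coloring half-open strips of width $\sqrt3/2$ alternately red and blue avoids the equilateral triangle of side~$1$.
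They conjectured in~\cite{EGMRSS3} that the answer to the \emph{equilateral problem} is negative, and that the answer to the \emph{triangle problem} is ``only the equilateral ones''.
They also showed that the two conjectures are equivalent.

The triangle conjecture was verified in~\cite{EGMRSS3} for several special families of shapes.
Shader~\cite{Shader76} proved it for right triangles, and Currier, Moore, and Yip~\cite{CMY24} for three equally spaced collinear points.
Other results restrict the coloring.
Jel\'inek, Kyn\v{c}l, Stola\v{r}, and Valla~\cite{JKSV09} proved the conjecture for polygonal colorings and for colorings with one closed color class.
Shkredov~\cite{Shkredov15} used Bessel functions to treat measurable colorings under conditions on the side lengths.
Estimates of that kind cannot reach triangles close to an equilateral one, for which the conjecture has remained open, to our knowledge, even in the measurable setting.

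We prove the conjecture for all triangles and all colorings.

\begin{theorem}\label{main}
Let\/ $T$ be a triangle that is not equilateral.
Then every\/ $2$-coloring of the plane contains a monochromatic copy of\/ $T$.
\end{theorem}

We deduce Theorem~\ref{main} from the solution of the equilateral problem.
Together, the two statements say that a $2$-coloring avoids at most one triangle up to congruence.

\begin{theorem}\label{two sizes}
No\/ $2$-coloring of the plane avoids equilateral triangles of two different sizes.
\end{theorem}

The proof uses one deep external result, the rigidity theorem of~\cite{OpenAI26}, which is stated in Section~\ref{sec:rigidity}.
In~\cite{OpenAI26}, it serves to turn an arbitrary coloring that avoids unit distance into a measurable one, by passing to an invariant random coloring and taking its continuous part.
We follow the same route.
Transfer theorems in higher dimensions were obtained by Davies~\cite{Davies26} and by Koshelev, Kupavskii, and Voronov~\cite{KKV26}.

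Two further ingredients are needed.
First, the rigidity theorem concerns points with algebraic coordinates, whereas the sides of a triangle can have a transcendental ratio.
We extend the theorem to arbitrary distances (Theorem~\ref{rigidity v2}) by showing that a rotation-invariant random subspace of the plane over the algebraic numbers is trivial.
Second, we must rule out measurable colorings for triangles arbitrarily close to equilateral.
This is done by the following result, which is the heart of the paper.
We identify the plane with $\setC$.

\begin{theorem}\label{measurable}
Let\/ $\rho>0$, let\/ $\alpha$ be an irrational multiple of\/ $\pi$, and let\/ $f\colon\setC\to\{-1,1\}$ be a Borel function.
Then the set of pairs\/ $(x,\theta)\in\setC\times[0,2\pi)$ for which the triangle\/ $\{x,\;x+\rho e^{i\theta},\;x+\rho e^{i(\theta+\alpha)}\}$ is monochromatic has positive measure.
\end{theorem}

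Section~\ref{sec:rigidity} contains the extension of the rigidity theorem.
Section~\ref{sec:measurable}, which can be read independently, proves Theorem~\ref{measurable}.
The two are combined in Section~\ref{sec:main} to prove Theorems~\ref{main} and~\ref{two sizes}.
In Section~\ref{sec:sparse}, we derive a finite and sparse version of Theorem~\ref{main}, analogous to the sparse versions of Gallai's theorem in~\cite{DKKSW,PV90}.

\section{The rigidity theorem with arbitrary distances}
\label{sec:rigidity}

Let $\setA\subset\setC$ be the field of algebraic numbers.
Throughout this section, $L$ is a countable algebraically closed subfield of $\setC$ that is closed under complex conjugation, and $U=\{u\in L:|u|=1\}$ is its group of rotations.
In particular, $\setA\subseteq L$.
We will use twice the following observation:
\begin{equation}\label{two units}
\text{every }z\in L\text{ with }|z|\leq 2\text{ is a sum of two elements of }U.
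\end{equation}
For $z\neq0$, the two elements are $\frac{z}{|z|}\bigl(\frac{|z|}{2}\pm i\sqrt{1-|z|^2/4}\bigr)$.

Let $\widehat L$ be the compact group of all characters of the additive group $L$, taken with the discrete topology.
The group $U$ acts on $\widehat L$ by $(u\chi)(z)=\chi(uz)$.
We call a character \emph{continuous} if it is continuous in the Euclidean topology, that is, if it has the form $z\mapsto e^{i\re(z\xi)}$ for some (unique) $\xi\in\setC$.
The set $C_L$ of continuous characters is $\sigma$-compact, and $\xi$ is a Borel function on it.

\begin{rigidity}[OpenAI {\cite[Sections 2--4]{OpenAI26}}]
Let\/ $\nu$ be a Borel probability measure on\/ $\widehat{\setA}$ that is invariant under all algebraic numbers of modulus\/ $1$.
If\/ $\nu(C_{\setA})=0$, then\/ $\nu$ is the Haar measure.
In particular, $\int\chi(z)\,d\nu(\chi)=0$ for every\/ $z\in\setA\setminus\{0\}$.
\end{rigidity}

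We need the same conclusion for larger fields.

\begin{theorem}\label{rigidity v2}
Let\/ $\mu$ be a\/ $U$-invariant Borel probability measure on\/ $\widehat L$.
Then, for every\/ $z\in L\setminus\{0\}$,
\[\int_{\widehat L}\chi(z)\,d\mu(\chi)=\int_{C_L}\chi(z)\,d\mu(\chi).\]
\end{theorem}

The Rigidity Theorem applies separately to each subgroup $\setA z$ of $L$.
The difficulty is that a character could be continuous on some of these subgroups and not on others.
The next lemma excludes this.
A \emph{random subspace} is a random $\setA$-linear subspace $W$ of $L$ for which all the events $\{z\in W\}$ are measurable.

\begin{lemma}\label{subspace}
Let\/ $W$ be a random subspace such that\/ $uW$ has the same distribution as\/ $W$ for every\/ $u\in U$.
Then, almost surely, $W=\{0\}$ or\/ $W=L$.
\end{lemma}

\begin{proof}
Fix $z\in L$ and $u\in U$.
We will show that
\begin{equation}\label{goal}
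\Prob(z\in W,\;zu\notin W)=0.
\end{equation}
This suffices.
Indeed, since $L$ is countable, it implies that $W$ is almost surely closed under multiplication by $U$, and hence, by~\eqref{two units}, under multiplication by $L$.

For $j\geq1$, let
\[a_j=j+ij^2,\qquad b_j=\frac{u-a_j}{1-\bar a_ju},\qquad \eta_j=\Prob(z\in W,\;zb_j\notin W).\]
We have $|a_j|>1$ and $b_j\in U$.
No four of the points $a_j$ lie on a line or on a circle: a line meets the parabola $y=x^2$ at most twice, and if a circle meets it in four points, then their abscissas sum to zero.

\begin{claim}\label{claim:small}
For every positive integer\/ $M$, we have\/ $\eta_1+\cdots+\eta_M\leq 2M^{3/4}$.
\end{claim}

\begin{proof}
Regard $b_j$ as a rational function of $u$.
For $j\neq k$, the function $b_j/b_k$ is finite at infinity and has simple poles at $1/\bar a_j$ and $a_k$.
Comparing residues gives
\begin{equation}\label{residues}
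\frac{b_j}{b_k}=c_{jk}+\frac{(\bar a_j-\bar a_k)\,b_j-(a_j-a_k)\,b_k^{-1}}{1-\bar a_ja_k}
\end{equation}
for some $c_{jk}\in\setA$.

Define a random bipartite graph $H$ on two copies of $\{1,\ldots,M\}$ by making $(j,k)$ an edge whenever
\[j\neq k,\qquad z\in W,\qquad zb_j\notin W,\qquad zb_j/b_k\in W.\]
Write $[w]$ for the class of $w$ in $L/W$.
If $(j,k)$ is an edge, then~\eqref{residues} yields
\[0\neq[zb_j]=\omega_{jk}\,[z/b_k],\qquad\text{where }\omega_{jk}=\frac{a_j-a_k}{\bar a_j-\bar a_k}.\]
A $4$-cycle with edges $(j,k)$, $(j,k')$, $(j',k)$, $(j',k')$ would thus force $\omega_{jk}\omega_{j'k'}=\omega_{jk'}\omega_{j'k}$.
This says that the cross-ratio of the four distinct points $a_j,a_{j'},a_k,a_{k'}$ is real, so they lie on a line or on a circle, which is impossible.
Hence $H$ has no $4$-cycle, and by the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST54}, it has at most $2M^{3/2}$ edges.

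Let $Y_j$ be the indicator of the event that $z\notin W$ and $z/b_j\in W$.
By invariance under $b_j$, we have $\Exp Y_j=\eta_j$, and for $j\neq k$, the expectation $\Exp Y_jY_k$ equals the probability that $(j,k)$ is an edge of $H$.
Therefore,
\[\Bigl(\sum_{j\leq M}\eta_j\Bigr)^2\leq\Exp\Bigl(\sum_{j\leq M}Y_j\Bigr)^2\leq M+2M^{3/2}\leq 4M^{3/2}.\qedhere\]
\end{proof}

\begin{claim}\label{claim:convex}
For every\/ $n\geq1$, we have\/ $\Prob(z\in W,\;zu^n\in W,\;zu\notin W)=0$.
\end{claim}

\begin{proof}
Let $J$ be a set of $n$ positive integers, and let $D(t)=\prod_{j\in J}(1-\bar a_jt)$.
By partial fractions, if $P\in\setA[t]$ has degree at most $n$, then $P(u)/D(u)$ is an $\setA$-linear combination of $1$ and the numbers $b_j$ with $j\in J$.
Write $tD(t)=P_1(t)+t^nP_2(t)$ with $\deg P_1<n$ and $\deg P_2\leq1$.
Then
\[zu=z\,\frac{P_1(u)}{D(u)}+zu^n\,\frac{P_2(u)}{D(u)},\]
so $zu$ is an $\setA$-linear combination of $z$, $zu^n$, and the numbers $zb_j$ and $zu^nb_j$ with $j\in J$.
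By invariance, $\Prob(zu^n\in W,\;zu^nb_j\notin W)=\eta_j$.
Hence the probability in the claim is at most $2\sum_{j\in J}\eta_j$.
By Claim~\ref{claim:small}, this sum can be made arbitrarily small by the choice of $J$.
\end{proof}

The sequence of events $\{zu^n\in W\}$ is stationary.
By the Poincar\'e recurrence theorem, almost surely on the event $\{z\in W\}$, there is $n\geq1$ with $zu^n\in W$.
Now, Claim~\ref{claim:convex} implies~\eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigidity v2}]
For $z\in L$, define a continuous map $R_z\colon\widehat L\to\widehat{\setA}$ by $(R_z\chi)(t)=\chi(tz)$, and let
\[W_\chi=\{z\in L:R_z\chi\in C_{\setA}\}.\]
This is an $\setA$-linear subspace of $L$, and $W_{u\chi}=u^{-1}W_\chi$.
Let $B=\{\chi:W_\chi=L\}$.
By Lemma~\ref{subspace}, for every $z\neq0$, the set $\{\chi:z\in W_\chi\}$ coincides with $B$ up to a $\mu$-null set.

Fix $z\neq0$, restrict $\mu$ to $\{\chi:z\notin W_\chi\}$, and take the image under $R_z$.
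The resulting measure on $\widehat{\setA}$ is invariant under algebraic rotations and vanishes on $C_{\setA}$.
By the Rigidity Theorem, it is a multiple of the Haar measure.
Integrating the value of a character at $t=1$, we obtain
\[\int_{\widehat L\setminus B}\chi(z)\,d\mu(\chi)=0.\]

Since $C_L\subseteq B$, it remains to show that almost every character in $B$ is continuous.
For $\chi\in B$ and $z\in L$, let $\xi_\chi(z)$ be the unique complex number such that
\[\chi(tz)=e^{i\re(t\xi_\chi(z))}\quad\text{for all }t\in\setA.\]
By uniqueness, the map $\xi_\chi\colon L\to\setC$ is $\setA$-linear, and $\xi_\chi(u)=\xi_{u\chi}(1)$ for $u\in U$.
The set $B$ is $U$-invariant, so on $B$, every $\xi_\chi(u)$ has the same distribution as $\xi_\chi(1)$.

Fix $z\in L$, and choose $t_n\in\setA$ with $|z-t_n|\leq 1/n$.
By~\eqref{two units}, the number $n(z-t_n)$ is a sum of two elements of $U$.
Consequently,
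\[\mu\bigl\{\chi\in B:|\xi_\chi(z)-t_n\xi_\chi(1)|>2/\sqrt n\bigr\}\leq 2\mu\bigl\{\chi\in B:|\xi_\chi(1)|>\sqrt n\bigr\},\]
and the right side tends to $0$.
Hence $\xi_\chi(z)=z\xi_\chi(1)$ for almost every $\chi\in B$.
As $L$ is countable, almost every $\chi\in B$ satisfies $\chi(z)=e^{i\re(z\xi_\chi(1))}$ for all $z\in L$.
\end{proof}

\section{Proof of Theorem \ref{measurable}}
\label{sec:measurable}

Suppose that a coloring avoids an isosceles triangle with unit legs and apex angle $\alpha$.
On the unit circle around a point where both colors are present, the rotation by $\alpha$ should swap the two colors, and an irrational rotation cannot do that measurably.
Looking at circles around such points is an idea of Falconer~\cite{Falconer81}, and it also appears in~\cite{OpenAI26}.
The obstacle is that the colors on a circle need not depend continuously on its center.
We get around it by showing that the colors are determined by the signs of circular averages, and that the restriction of these averages to a circle does depend continuously on the center.

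\begin{proof}[Proof of Theorem~\ref{measurable}]
We can assume that $\rho=1$.
Suppose that the triangle in question is non-monochromatic for almost every $(x,\theta)$.

All integrals over $\theta$, norms $\|\cdot\|_1$, and Fourier coefficients refer to the uniform probability measure on $[0,2\pi)$.
For a bounded Borel function $h$ on $\setC$, let $Sh(x)=\int h(x+e^{i\theta})\,d\theta$, which is a Borel function defined at every point.
Put
\[g=Sf,\qquad F_x(\theta)=f(x+e^{i\theta}),\qquad G_x(\theta)=g(x+e^{i\theta}).\]

\begin{claim}\label{claim:sign}
For almost every\/ $x$, we have\/ $f(x)g(x)=-|g(x)|$ and, for all integers\/ $n$,
\[|\widehat{F_x}(n)|\leq\frac{2|g(x)|}{|1+e^{in\alpha}|}.\]
\end{claim}

\begin{claimproofplaceholder}
\end{claimproofplaceholder}
\begin{proof}
Let $s_x(\theta)=F_x(\theta)+F_x(\theta+\alpha)$.
Our assumption means that $f(x)s_x(\theta)\leq0$ for almost every $(x,\theta)$.
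Since $s_x$ has integral $2g(x)$, we get $f(x)g(x)\leq0$ and $\|s_x\|_1=2|g(x)|$ for almost every $x$.
The $n$th Fourier coefficient of $s_x$ is $(1+e^{in\alpha})\widehat{F_x}(n)$, and $1+e^{in\alpha}\neq0$ because $\alpha/\pi$ is irrational.
\end{proof}

\begin{claim}\label{claim:continuous}
The map\/ $x\mapsto G_x$ is continuous from\/ $\setC$ to\/ $L^1[0,2\pi)$.
\end{claim}

\begin{proof}
The sum of two independent uniformly random unit vectors has an integrable density $w$, supported on the disk of radius $2$.
Let $\Delta_v(y)=|f(y+v)-f(y)|$.
For every $x$ and every $K>0$,
\[\|G_{x+v}-G_x\|_1\leq S(S\Delta_v)(x)=\int\Delta_v(x+y)w(y)\,dy\leq K\int_{|y|\leq2}\Delta_v(x+y)\,dy+2\int_{w>K}w(y)\,dy.\]
The last term is small when $K$ is large.
For fixed $K$, the preceding term tends to $0$ as $v\to0$, by continuity of translations in $L^1$.
\end{proof}

Let $N=\{x\in\setC:\|G_x\|_1>0\}$.

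\begin{claim}\label{claim:bounded below}
Every\/ $x_0\in N$ has a neighborhood on which\/ $|g|$ is almost everywhere at least some positive constant.
\end{claim}

\begin{proof}
Let $\kappa=\|G_{x_0}\|_1$, and choose a trigonometric polynomial $p$ with $\|G_{x_0}-p\|_1\leq\kappa/4$.
By Claim~\ref{claim:continuous}, all $x$ in some neighborhood of $x_0$ satisfy $\|G_x-G_{x_0}\|_1\leq\kappa/4$.
By Claim~\ref{claim:sign} and Fubini's theorem, $\int F_xG_x\,d\theta=-\|G_x\|_1$ for almost every $x$.
Since $|F_x|=1$, almost every $x$ in the neighborhood satisfies
\[\Bigl|\int F_x\,p\,d\theta\Bigr|\geq\|G_x\|_1-\|G_x-p\|_1\geq\frac{3\kappa}{4}-\frac{\kappa}{2}=\frac\kappa4.\]
The left side involves only finitely many Fourier coefficients of $F_x$.
By Claim~\ref{claim:sign}, it is at most $c|g(x)|$ for a constant $c>0$ depending only on $p$ and $\alpha$.
\end{proof}

\begin{claim}\label{claim:everything}
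We have\/ $N=\setC$.
\end{claim}

\begin{proof}
If $N$ is empty, then $g=0$ almost everywhere.
By Claim~\ref{claim:sign}, all Fourier coefficients of $F_x$ then vanish for almost every $x$, contrary to $|F_x|=1$.
So $N$ is non-empty.

Let $x_0\in N$ and $|x-x_0|=1$.
By Claim~\ref{claim:bounded below}, we have $|g|\geq\eta>0$ almost everywhere on a disk around $x_0$.
There is an interval of angles $I$, of measure $|I|>0$, such that $x'+e^{i\theta}$ lies in this disk for all $\theta\in I$ and all $x'$ close enough to $x$.
By Fubini's theorem, $\|G_{x'}\|_1\geq\eta|I|$ for almost all these $x'$, so $x\in N$ by Claim~\ref{claim:continuous}.
Any two points of the plane are joined by a sequence of unit steps, and the claim follows.
\end{proof}

It remains to see that an average over circles cannot jump from positive values to negative ones.
This is a version of the known fact that an integer-valued function with half a derivative in $L^2$ is constant; see~\cite{Brezis02}.

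Let $D_R$ be the open disk of radius $R$ around the origin.
By Claims~\ref{claim:bounded below} and~\ref{claim:everything} and by compactness, there is $\eta>0$ such that $|g|\geq\eta$ almost everywhere on $D_{R+1}$.
Let $|v|\leq1$.
For almost every $x\in D_R$ with $f(x+v)\neq f(x)$, the numbers $g(x+v)$ and $g(x)$ have opposite signs, so they differ by at least $2\eta$.
Let $f_0$ equal $f$ on $D_{R+2}$ and $0$ elsewhere, so that $g=Sf_0$ on $D_{R+1}$.
The operator $S$ multiplies the Fourier transform by the Bessel function $J_0(|\xi|)$, and $J_0(t)^2=O(1/t)$.
By Plancherel's theorem, for an absolute constant $c$,
\begin{align*}
\int_{D_R}|f(x+v)-f(x)|\,dx&\leq\frac{1}{2\eta^2}\int_{\setC}|Sf_0(x+v)-Sf_0(x)|^2\,dx\\
&\leq\frac{c\,|v|}{\eta^2}\int_{\setC}\min\Bigl\{|v||\xi|,\,\frac{1}{|v||\xi|}\Bigr\}\,|\widehat{f_0}(\xi)|^2\,d\xi.
\end{align*}
By dominated convergence, the right side is $o(|v|)$ as $v\to0$.
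Hence the distributional gradient of $f$ vanishes on $D_R$.
As $R$ is arbitrary, $f$ is constant almost everywhere.
Then almost all the triangles are monochromatic, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{sec:main}

\subsection{Outline}

Theorem~\ref{main} reduces to Theorem~\ref{two sizes} by Lemma~\ref{eight points} below.
To prove Theorem~\ref{two sizes}, we suppose that a coloring avoids the equilateral triangles of sides $1$ and $r>1$, and we proceed as follows.

\begin{enumerate}
\item \emph{Averaging over rigid motions.}
We obtain an invariant random coloring of a countable dense set in which the colors of two points at distance $1$ or $r$ have correlation exactly $-\frac13$.

\item \emph{Applying rigidity.}
By Theorem~\ref{rigidity v2}, the correlation at non-zero distances is a mixture of Bessel functions.
An estimate of the kind used in~\cite{Shkredov15} then gives $r<\frac85$.

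\item \emph{Choosing a triangle.}
For $1<r<\frac85$, at least one of the isosceles triangles with sides $(1,1,r)$ and $(r,r,1)$ has an apex angle that is an irrational multiple of $\pi$.

\item \emph{Passing to a measurable coloring.}
The continuous part of the random coloring yields a Borel coloring in which almost no copy of that triangle is monochromatic.
This contradicts Theorem~\ref{measurable}.
\end{enumerate}

\subsection{Proof of Theorems \ref{main} and \ref{two sizes}}

We start with three lemmas.
The first is from~\cite{EGMRSS3}, and we include its proof to make clear that no reflections are needed.
Let $\zeta=e^{i\pi/3}$, so that $\zeta^2=\zeta-1$.

\begin{lemma}\label{eight points}
If a\/ $2$-coloring avoids a triangle with a side of length\/ $a$, then it avoids the equilateral triangle of side\/ $a$.
\end{lemma}

\begin{proof}
Let the avoided triangle be $T=\{0,x,y\}$ with $|x|=a$, and suppose that some equilateral triangle of side $a$ is red.
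After moving the coloring by a rotation and a translation, we can assume that it is $\{0,x,\zeta x\}$.
The images of $T$ under the maps taking $z$ to
\[z,\qquad \zeta z,\qquad \zeta x-\zeta^2z,\qquad y+\zeta^2z,\qquad y+\zeta x-\zeta z,\qquad y+\zeta x-z\]
are, respectively,
\begin{gather*}
\{0,\,x,\,y\},\qquad\{0,\,\zeta x,\,\zeta y\},\qquad\{\zeta x,\,x,\,\zeta x-\zeta^2y\},\\
\{y,\,y+\zeta^2x,\,\zeta y\},\qquad\{y+\zeta x,\,y,\,\zeta x-\zeta^2y\},\qquad\{y+\zeta x,\,y+\zeta^2x,\,\zeta x\}.
\end{gather*}
The first three force $y$, $\zeta y$, and $\zeta x-\zeta^2y$ to be blue.
The next two force $y+\zeta^2x$ and $y+\zeta x$ to be red.
Then the last one is red, which is a contradiction.
\end{proof}

\begin{lemma}\label{bessel}
If\/ $r\geq\frac85$, then\/ $J_0(t)+J_0(rt)\geq-0.664$ for all\/ $t\geq0$.
\end{lemma}

\begin{proof}
We use standard facts and tabulated values~\cite[Chapter~9]{AS64}.
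The function $J_0$ decreases from $1$ to its global minimum $-0.4027\ldots$, attained at $3.83\ldots$, and then increases up to the point $7.01\ldots$.
All of its later local minima exceed $-0.25$.
Since $J_0(3)=-0.2600\ldots$ and $J_0(4.8)=-0.2404\ldots$, we have $J_0\geq-0.261$ outside the interval $(3,4.8)$.
The numbers $t$ and $rt$ cannot both lie in this interval, so the sum is at least $-0.403-0.261$.
\end{proof}

\begin{lemma}\label{angles}
Let\/ $1<r<\frac85$, and let\/ $\alpha$ and\/ $\beta$ be the apex angles of the isosceles triangles with sides\/ $(1,1,r)$ and\/ $(r,r,1)$.
Then\/ $\alpha/\pi$ or\/ $\beta/\pi$ is irrational.
\end{lemma}

\begin{proof}
We have $r^2=2-2\cos\alpha$ and $r^{-2}=2-2\cos\beta$.
Suppose that $\alpha/\pi$ and $\beta/\pi$ are both rational.
Then $r^2$ and $r^{-2}$ are algebraic integers all of whose conjugates lie in $[0,4]$, and hence in $[\frac14,4]$.
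So all conjugates of the algebraic integer $s=r^2+r^{-2}-3$ lie in $[-1,\frac54]$.
On this interval, $|t^3-t|<1$.
Thus the norm of $s^3-s$ is an integer of absolute value less than $1$, which gives $s\in\{-1,0,1\}$.
However, $1<r<\frac85$ implies $-1<s<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two sizes}]
After rescaling, suppose that a $2$-coloring avoids the equilateral triangles of sides $1$ and $r>1$.
Let $L$ be the algebraic closure of $\setQ(r)$ in $\setC$.
It is countable and closed under conjugation, so Section~\ref{sec:rigidity} applies to $L$ and its group of rotations $U$.

Let $\Omega\subseteq\{-1,1\}^L$ be the set of colorings of $L$ with no monochromatic equilateral triangle of side $1$ or $r$.
It is non-empty, compact, and invariant under the group of maps $z\mapsto uz+w$ with $u\in U$ and $w\in L$.
This group is countable and solvable, hence amenable, so there is an invariant Borel probability measure $\Prob$ on $\Omega$.
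Let $X_z\in\{-1,1\}$ be the color of $z$, viewed as a random variable.

Translations of colorings induce unitary operators $\tau_z$ on $L^2(\Omega,\Prob)$, for $z\in L$, with $\tau_zX_w=X_{w+z}$.
By the spectral theorem, $\tau_z=\int\chi(z)\,d\Pi(\chi)$ for a projection-valued measure $\Pi$ on $\widehat L$.
The probability measure $\mu=\langle\Pi(\cdot)X_0,X_0\rangle$ satisfies
\[\int\chi(z-w)\,d\mu(\chi)=\Exp X_zX_w.\]
The right side is invariant under $U$, and therefore so is $\mu$.
Identify $C_L$ with $\setC$ via the parameter $\xi$, let $\nu$ be the restriction of $\mu$ to $C_L$, and define
\[\psi(z)=\int_{\setC}e^{i\re(z\xi)}\,d\nu(\xi)\quad\text{for }z\in\setC.\]

\begin{claim}\label{claim:correlation}
We have\/ $\psi(z)=-\frac13$ for all\/ $z\in\setC$ with\/ $|z|\in\{1,r\}$.
Moreover, $r<\frac85$.
\end{claim}

\begin{proof}
The function $\psi$ is continuous and $U$-invariant, and $U$ is dense in the unit circle.
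So $\psi(z)$ depends only on $|z|$, and averaging over the circle gives $\psi(z)=\int J_0(|z||\xi|)\,d\nu(\xi)$.
By Theorem~\ref{rigidity v2}, we have $\Exp X_zX_w=\psi(z-w)$ for all distinct $z,w\in L$.

Let $s\in\{1,r\}$.
The triangle $\{0,s,\zeta s\}\subset L$ is never monochromatic, so
\[X_0X_s+X_sX_{\zeta s}+X_{\zeta s}X_0=-1.\]
Taking expectations gives $3\psi(s)=-1$.
Since $\nu$ has total mass at most $1$, if $r\geq\frac85$, then Lemma~\ref{bessel} yields $-\frac23=\psi(1)+\psi(r)\geq-0.664$, which is false.
\end{proof}

\begin{claim}\label{claim:process}
There is a Borel function\/ $Y\colon\setC\times\Omega\to[-1,1]$ such that the random variables\/ $Y_z=Y(z,\cdot)$ satisfy\/ $\Exp Y_zY_w=\psi(z-w)$ for all\/ $z,w\in\setC$.
\end{claim}

\begin{proof}
Let $\mathcal H$ be the set of all $V\in L^2(\Omega,\Prob)$ such that $\|\tau_zV-V\|_2\to0$ as $z\in L$ tends to $0$ in the Euclidean topology.
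It is exactly the range of the orthogonal projection $\Pi(C_L)$.
Indeed, the range is contained in $\mathcal H$ by dominated convergence.
Conversely, for $V\in\mathcal H$, the positive definite function $z\mapsto\langle\tau_zV,V\rangle$ extends continuously to $\setC$, so by Bochner's theorem, the spectral measure of $V$ is concentrated on $C_L$.

Let $V=\Pi(C_L)X_0$, which is the unique element of $\mathcal H$ closest to $X_0$.
Let $q\colon\setC\to[-1,1]$ be the nearest-point projection.
Since $q$ is $1$-Lipschitz and $\tau_z(q\circ V)=q\circ\tau_zV$, we have $q\circ V\in\mathcal H$.
Also, $|X_0-q\circ V|\leq|X_0-V|$ pointwise.
Hence $V=q\circ V$, that is, $V$ takes values in $[-1,1]$.

For $z,w\in L$, we have $\Exp(\tau_zV)(\tau_wV)=\psi(z-w)$.
The map $z\mapsto\tau_zV$ is uniformly continuous, so it extends to a uniformly continuous map $z\mapsto V_z$ from $\setC$ to $L^2(\Omega,\Prob)$ with the same correlations.
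To get a jointly measurable version, fix Borel representatives of the $\tau_zV$ with values in $[-1,1]$.
For each $n$, choose a Borel map $p_n\colon\setC\to L$ that rounds to a grid so fine that $\|\tau_{p_n(z)}V-V_z\|_2\leq2^{-n}$ for all $z$.
Put $Y_z=\limsup_n\tau_{p_n(z)}V$.
Then $Y$ is Borel, and for each $z$, we have $Y_z=V_z$ almost surely.
\end{proof}

By Claim~\ref{claim:correlation} and Lemma~\ref{angles}, there is an isosceles triangle with all sides in $\{1,r\}$ whose apex angle $\alpha$ is an irrational multiple of $\pi$.
Let $\rho$ be the length of its legs.
Fix $x\in\setC$ and $\theta\in[0,2\pi)$, let $y=x+\rho e^{i\theta}$ and $z=x+\rho e^{i(\theta+\alpha)}$, and consider
\[Q=Y_xY_y+Y_yY_z+Y_zY_x.\]
We have $Q\geq-1$, because a multilinear function on $[-1,1]^3$ attains its minimum at a vertex.
On the other hand, $\Exp Q=-1$ by Claims~\ref{claim:correlation} and~\ref{claim:process}.
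Hence $Q=-1$ almost surely.

By Fubini's theorem, there is an outcome in $\Omega$ for which $Q=-1$ for almost every $(x,\theta)$.
For this outcome, let $f(w)=1$ if $Y_w\geq0$ and $f(w)=-1$ otherwise.
A triangle that is monochromatic under $f$ has $Q\geq0$.
So $f$ is a Borel coloring in which almost none of these triangles is monochromatic, contrary to Theorem~\ref{measurable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A non-equilateral triangle has two sides of different lengths.
By Lemma~\ref{eight points}, a $2$-coloring that avoids it also avoids equilateral triangles of two different sizes.
This is impossible by Theorem~\ref{two sizes}.
\end{proof}

\section{A sparse version of Theorem \ref{main}}
\label{sec:sparse}

A \emph{cycle} of length $\ell\geq2$ in a collection of sets consists of distinct members $T_1,\ldots,T_\ell$ and distinct points $x_1,\ldots,x_\ell$ such that $x_{j-1},x_j\in T_j$ for all $j$, with indices modulo $\ell$.
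The earlier proofs for special triangles rely on small configurations in which the triangles overlap heavily.
We finish by noting that short cycles among the copies can always be dispensed with.
The proof is a standard application of the deletion method.

\begin{theorem}\label{sparse}
For every non-equilateral triangle\/ $T$ and every integer\/ $g\geq3$, there exist a finite set\/ $X\subset\setC$ and a collection\/ $\calT$ of copies of\/ $T$ in\/ $X$ such that
\begin{enumerate}
\item $\calT$ has no cycle of length less than\/ $g$,
\item in every\/ $2$-coloring of\/ $X$, some member of\/ $\calT$ is monochromatic.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{main} and compactness, there is a finite set $X_0$ every $2$-coloring of which contains a monochromatic copy of $T$.
Let $m=|X_0|$, and let $n$ be large.
For generic complex numbers $u_1,\ldots,u_n$ of modulus $1$, the map $(x_1,\ldots,x_n)\mapsto\sum_ju_jx_j$ is injective on $X_0^n$.
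Identify $X_0^n$ with its image $X$, and put $N=m^n$.
Varying one coordinate and fixing the others gives a \emph{fiber}, which is a copy of $X_0$.
There are $nN/m$ fibers, and any two share at most one point.
Let $\calT_0$ be the collection of all copies of $T$ contained in a fiber.
Every $2$-coloring of $X$ makes at least $nN/m$ of them monochromatic.

Keep each member of $\calT_0$ independently with probability $p=4m/n$.
For a fixed coloring, the expected number of monochromatic members kept is at least $4N$.
By Chernoff's bound, fewer than $N$ are kept with probability at most $e^{-9N/8}$.
So, with probability tending to $1$, each of the $2^N$ colorings has at least $N$ monochromatic members kept.

Consecutive points of a cycle in $\calT_0$ differ in exactly one coordinate, and every coordinate that changes along the cycle changes at least twice.
Hence there are $O(Nn^{\ell/2})$ cycles of length $\ell<g$, where the constant depends only on $m$ and $g$.
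Each survives with probability $p^\ell$, so the expected number of surviving cycles of length less than $g$ is $O(N/n)$.
With probability tending to $1$, there are fewer than $N$ of them.
Fix an outcome with both properties, and delete one member from each such cycle to obtain $\calT$.
\end{proof}

\end{document}
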